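\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\bE{{\mathbb E}}
\def\cC{{\mathscr C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cX{{\mathcal X}}

\begin{document}

\title{Exponentially many Ekedahl-Oort strata meet the Torelli locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

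\begin{abstract}
Fix a prime $p$ and an integer $R$. We prove that every symmetric ${\rm BT}_1$ group scheme of rank $p^{2h}$ which is killed by $F^R$ is the local-local part of the $p$-torsion of the Jacobian of a smooth curve of every genus $g \geq Ch$, where $C$ depends only on $p$ and $R$. The same holds for Newton polygons with slopes in $[1/R, 1-1/R]$, with no restriction on the denominators. It follows that, in every positive characteristic, smooth curves of large genus $g$ realize at least $2^{cg}$ Ekedahl-Oort types and at least $\exp(cg^{2/3})$ Newton polygons. Both counts are optimal up to the constant $c>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. The $p$-torsion group scheme of a principally polarized abelian variety of dimension $g$ over $k$ lies in one of $2^g$ isomorphism classes, called Ekedahl-Oort types. A central problem about curves in characteristic $p$ is to decide which of these types, and which Newton polygons, occur for the Jacobian $J_X$ of a smooth curve $X$; see the survey \cite{P:survey}. Elkin and Pries solved the first problem for hyperelliptic curves in characteristic $2$ \cite{EP}. The types which they find are indexed by the partitions of $g+1$, so there are $\exp(O(\sqrt g))$ of them. A dimension count predicts the same order of magnitude for all curves, because only $\exp(O(\sqrt g))$ Ekedahl-Oort strata of ${\mathcal A}_g$ have codimension at most $3g-3$.

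In this paper, we show that the true number is exponential in $g$, in every characteristic. We deduce this from an existence theorem in which a positive proportion of $J_X[p]$ is prescribed freely, subject only to a bound on the order of nilpotence of Frobenius.

\begin{notation}
A {\it symmetric ${\rm BT}_1$ group scheme} of rank $p^{2h}$ is a group scheme isomorphic to the $p$-torsion of a principally polarized abelian variety of dimension $h \geq 1$ over $k$. Let ${\rm EO}_p(g)$ be the number of Ekedahl-Oort types, and let ${\rm NP}_p(g)$ be the number of Newton polygons, which occur for Jacobians of smooth $k$-curves of genus $g$.
\end{notation}

\begin{theorem} \label{Tmain}
For each prime $p$ and integer $R \geq 2$, there is a constant $C=C(p,R)$ with the following property. Suppose $G$ is a symmetric ${\rm BT}_1$ group scheme of rank $p^{2h}$ which is killed by $F^R$. Then, for every $g \geq Ch$, there is a smooth projective connected $k$-curve $X$ of genus $g$ with
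$$J_X[p] \simeq G \oplus (\ZZ/p \oplus \mu_p)^{g-h}.$$
\end{theorem}

Theorem \ref{Tmain} has the following two applications.

\begin{theorem} \label{Tnewton}
Suppose $\cP$ is a symmetric Newton polygon of height $2g$ and $p$-rank at least $(1-1/C(p,R))g$, whose slopes other than $0$ and $1$ lie in $[1/R,1-1/R]$. Then $\cP$ is the Newton polygon of a smooth $k$-curve of genus $g$.
\end{theorem}

\begin{theorem} \label{Tcount}
For each prime $p$, there is a constant $c>0$ such that, for all large $g$,
$${\rm EO}_p(g) \geq 2^{cg} \quad \text{and} \quad {\rm NP}_p(g) \geq \exp(cg^{2/3}).$$
Thus $\log {\rm EO}_p(g)$ has order of magnitude $g$, and $\log {\rm NP}_p(g)$ has order of magnitude $g^{2/3}$, exactly as for all principally polarized abelian varieties.
\end{theorem}

Two features of these results deserve comment. First, the intersections which they produce are very unlikely ones. The Ekedahl-Oort strata used for Theorem \ref{Tcount} have codimension of order $g^2$ in ${\mathcal A}_g$. Also, Theorem \ref{Tnewton} realizes the Newton polygon with slopes $0$, $(h-1)/2h$, $(h+1)/2h$, $1$ and $p$-rank $g-h$, for every odd $h \geq 3$ up to a constant times $g$. Polygons with large codimension and large denominators were expected to be the hardest ones to realize \cite[Expectation 8.5.4]{O:problems}.

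Second, the linear bound in Theorem \ref{Tmain} is optimal. Some ordinary part is needed, by Ekedahl's bound on the genus of a superspecial curve \cite{Ekedahl}. In fact, Re's bound on the $a$-number \cite{Re} shows that it must be a positive proportion of the whole when $G$ is superspecial and $h$ is large. We do not know whether $C$ can be chosen independently of $R$, and the method gives no curves of small $p$-rank.

Earlier existence results valid for all $p$ and all large $g$ concern strata of small codimension. Every $p$-rank occurs \cite{FvdG}, as do certain group schemes of $p$-rank at least $g-3$ \cite{P:large} and all Newton polygons of $p$-rank at least $g-4$ \cite{P:oort}. Unlikely strata have been reached using curves with many automorphisms and their degenerations, e.g., \cite{GV, LMPT, KM, Schmidt}. The closest result to Theorem \ref{Tmain} is due to Pries and Ulmer, who show that every ${\rm BT}_1$ group scheme is a direct factor of the $p$-torsion of the Jacobian of a Fermat quotient \cite{PU}. They need no hypothesis on $F$, but the genus is in general exponential in $h$ and the complementary factor is not ordinary.

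The proof starts from an ordinary curve $Y$ over $\FF_{p^2}$ with many rational points \cite{GS}. Its Frobenius endomorphism has bounded degree, many fixed points, and long orbits. This lets us encode an arbitrary permutation of $m$ letters in a vector bundle of {\it bounded} rank on a curve of genus $O(m)$. We then construct a cover $X \to Y$ of bounded degree which carries an exact differential twisted by this bundle, in the spirit of \cite{Tango}. The cover is obtained by gluing pairs of points on a disconnected cover and smoothing the nodes, as in \cite{GHS}. The nodes remove most of the obstructions to deforming the differential, and the others vanish by the residue theorem, much as in the theory of semiregularity \cite{Bloch}.

The paper is organized as follows. Section \ref{Snot} fixes notation and gives a criterion for recognizing a Dieudonn\'e module. The vector bundle and the disconnected cover are built in Section \ref{Scover}, and the cover is smoothed in Section \ref{Sdef}. Section \ref{Sderham} computes the de Rham cohomology of the resulting curve. The three theorems are proved in Section \ref{Seo}.

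\section{Notation} \label{Snot}

It suffices to prove the theorems for $k=\overline{\FF}_p$, and we assume this from now on. Curves are smooth, projective and connected unless stated otherwise. A {\it cover} of a curve is a finite generically \'etale morphism from a disjoint union of curves. The constants implied by the symbol $O$ depend only on $p$ and $R$. We write $[i=j]$ for the Kronecker delta.

\subsection{Dieudonn\'e modules}

Let $D$ be the Dieudonn\'e module of a symmetric ${\rm BT}_1$ group scheme over an algebraically closed field. It is a module over the usual ring $\bE=k[F,V]$, in which $FV=VF=0$. It has a symplectic pairing with $\langle F\theta,\theta'\rangle=\langle \theta,V\theta'\rangle^p$, and $\ker F={\rm im}\, V$ is dual to $\overline D:=D/\ker F$. The subspace
$$W:=\ker F \cap \ker V$$
is the annihilator of $F\overline D$, and its dimension is the $a$-number. If $\theta \in \overline D$ and $F\theta=0$ in $\overline D$, let $\Psi(\theta) \in W$ be the image under $F$ of any lift of $\theta$ to $D$.

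For a Jacobian, $D=\HH^1_{\rm dR}(X)$ by \cite{Oda}. In this case $\ker F=\HH^0(X,\Omega^1)$ and $\overline D=\HH^1(X,\cO)$, and $W=W(X)$ is the space of exact holomorphic $1$-forms. If the $p$th power of a \v{C}ech cocycle for $\theta$ is the coboundary of $(f_i)$, then $\Psi(\theta)=\pm df_i$. Such universal signs play no role below.

Given positive integers $\mathbf a=(a_1,\ldots,a_m)$ and a permutation $\gamma$ of $\{1,\ldots,m\}$, let $M(\mathbf a,\gamma)$ be the $\bE$-module with generators $\vartheta_1,\ldots,\vartheta_m$ and relations
$$F^{a_j}\vartheta_j=V^{a_{\gamma(j)}}\vartheta_{\gamma^2(j)}.$$
The elements $F^i\vartheta_j$ for $0 \leq i \leq a_j$ and $V^i\vartheta_{\gamma(j)}$ for $0<i<a_j$ span it, so its dimension is at most $2\sum a_j$. The next lemma is an instance of the description of $D$ by its Hasse-Witt triple \cite{Moonen}.

\begin{lemma} \label{Lrecognize}
Suppose $\dim W \leq m$ and $\theta_1,\ldots,\theta_m \in \overline D$ satisfy $F^{a_j}\theta_j=0$. Let $\omega_j=\Psi(F^{a_j-1}\theta_j)$, and suppose that $\langle \theta_i,\omega_j\rangle \neq 0$ if and only if $i=\gamma(j)$. Then the local-local part of $D$ is isomorphic to $M(\mathbf a,\gamma)$.
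\end{lemma}

\begin{proof}
The ordinary part of $D$ splits off orthogonally, so we can suppose that $F$ is nilpotent. By hypothesis, the $\omega_j$ are a basis of $W$, and so the $\theta_j$ are a basis of $\overline D/F\overline D$. Thus the elements $F^i\theta_j$ with $0 \leq i<a_j$ span $\overline D$. They are independent because the $F^{a_j-1}\theta_j$ are. Let $\eta_{j,i}$ be the dual basis of $\ker F$. Then $V\eta_{j,i}=\eta_{j,i-1}$ for $i>0$, and $\omega_j$ is a non-zero multiple of $\eta_{\gamma(j),0}$.

Choose lifts $\vartheta_j \in D$ of the $\theta_j$. After changing them by elements of $\ker F$, each $V\vartheta_j$ is in the span of the $\eta_{l,a_l-1}$. Since $\langle F^{a_l-1}\theta_l,V\vartheta_j\rangle^p=\langle \omega_l,\vartheta_j\rangle$, the element $V\vartheta_{\gamma(l)}$ is a non-zero multiple of $\eta_{l,a_l-1}$. So the $\vartheta_j$ generate $D$ and satisfy the relations of $M(\mathbf a,\gamma)$ up to non-zero scalars. These scalars can be removed by rescaling the $\vartheta_j$, since each cycle of $\gamma^2$ leads to one equation $\lambda^{p^n}=c\lambda$ with $n>0$ and $c \neq 0$. The resulting surjection $M(\mathbf a,\gamma) \to D$ is an isomorphism because $\dim D=2\sum a_j$.
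\end{proof}

\begin{lemma} \label{Lnormal}
If $G$ is as in Theorem \ref{Tmain}, then its Dieudonn\'e module is isomorphic to some $M(\mathbf a,\gamma)$ with $\sum a_j=h$, with $a_j \leq R$, and with $|\gamma(j)-j| \leq 2$ for all $j$.
\end{lemma}

\begin{proof}
By \cite[Section 9.1]{O:strat}, $D$ has a symplectic basis $X_1,\ldots,X_h,Y_1,\ldots,Y_h$ such that $F$ kills the $Y_i$ and sends the $X_i$ to distinct basis vectors. Since $F^R=0$, the $X_i$ fall into chains $\theta_j,F\theta_j,\ldots,F^{a_j-1}\theta_j$ with $a_j \leq R$, where $\omega_j=F^{a_j}\theta_j$ is one of the $Y_i$. The $\omega_j$ span $W$, which is the annihilator of $F\overline D$. So they are the basis vectors dual to the $\theta_i$, in some order, and Lemma \ref{Lrecognize} applies. Finally, relabel the indices so that each cycle of $\gamma$ occupies an interval and has the pattern $1 \mapsto 3 \mapsto 5 \mapsto \cdots \mapsto 4 \mapsto 2 \mapsto 1$.
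\end{proof}

\subsection{Covers and the Cartier operator} \label{Scartier}

Let $Y$ be a curve with function field $K$ and completed local rings $O_y$. Given a cover $\pi:X_0 \to Y$, let $\cK$ be its algebra of rational functions, and let $\Tr$ be the trace to $K$. For $y \in Y$, let $\cO_y \subset \cK_y$ be the products of the completed local rings and local fields of $X_0$ above $y$. Let $\Res_y$ be the sum of the residues at these points, so that $\Res_y(f\beta)$ is the residue of $\Tr(f)\beta$ when $\beta$ is a form on $Y$.

The Cartier operator $\cC$ satisfies $\cC(f^p\omega)=f\cC(\omega)$, its kernel consists of the exact forms, and
\begin{equation} \label{Eadjoint}
\Res_y(f^p\omega)=\bigl(\Res_y(f\,\cC\omega)\bigr)^p.
\end{equation}
The curve $Y$ is ordinary if and only if $W(Y)=0$, if and only if $F$ is bijective on $\HH^1(Y,\cO)$.

Let $\cE$ be a vector bundle of rank $r$ on $Y$, let $\cE^{(p)}$ be its pullback by absolute Frobenius, and let $\cF$ be the dual of $\cE^{(p)}$. A local basis of $\cE$ gives coordinates on all of these bundles. Contraction is denoted by a dot, so that $u^p \cdot x=\sum u_i^px_i$ for $u \in \cE$ and $x \in \cF \otimes \cK$. The transition matrices of $\cF$ have entries in $K^p$. Thus the following are well defined coordinatewise: $dx$; the $p$th power $\xi^p \in \cF \otimes \cK$ of $\xi \in \cE^\vee \otimes \cK$; and $\cC:\cE^{(p)} \otimes \Omega_\cK \to \cE \otimes \Omega_\cK$.

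\section{Results about vector bundles and covers} \label{Scover}

Until the end of Section \ref{Sderham}, fix $\mathbf a$ and $\gamma$ with $a_j \leq R$ and $|\gamma(j)-j| \leq 2$ for $1 \leq j \leq m$.

\subsection{A vector bundle which encodes a permutation}

\begin{lemma} \label{Ltower}
There is an ordinary curve $Y$ over $\FF_{p^2}$ of genus $O(m)$ with at least $m$ rational points.
\end{lemma}

\begin{proof}
Consider the Garcia-Stichtenoth tower $z_{n+1}^p-z_{n+1}=z_n^p/(1-z_n^{p-1})$; see \cite{GS} and \cite[Section 7.4]{sti}. Its $n$th curve has at least $(p^2-p)p^n$ rational points and genus at most $p^{n+1}+1$. Each step is a $\ZZ/p$-cover in which every ramified point has different exponent $2(p-1)$. For such a cover, the Riemann-Hurwitz formula for the genus agrees with the Deuring-Shafarevich formula for the $p$-rank. So every curve in the tower is ordinary; see also \cite{BB}.
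\end{proof}

\begin{proposition} \label{Pbundle}
On the curve $Y$, there exist a globally generated vector bundle $\cE$ of rank $r=O(1)$, a basis $e_1,\ldots,e_m$ of $\HH^0(Y,\cE)$, distinct points $y_1,\ldots,y_m$, and linear functionals $\ell_j$ and $\ell_j'$ on the fiber of $\cE$ at $y_j$, such that
$$\ell_j(e_i)=[i=j] \quad \text{and} \quad \ell'_j(e_i)=[i=\gamma(j)].$$
\end{proposition}

\begin{proof}
Let $\Fr:Y \to Y$ be the $p^2$-power Frobenius endomorphism, which is a $k$-morphism of degree $p^2$. Let $B$ be a sum of $m$ distinct fixed points of $\Fr$. Choose distinct points $Q_1,\ldots,Q_{m+2}$ with $Q_{i+1}=\Fr(Q_i)$. Let $L$ be a general line bundle of degree $g_Y-1+m$. Then $L(-B)$ and $L(-Q_1-\cdots-Q_m)$ have no cohomology. So, after trivializing the fibers $L|_{Q_j}$, the space $\HH^0(Y,L)$ has a basis with $e_i(Q_j)=[i=j]$.

For each $n$, one has $\HH^0(Y,\Fr^n_*L)=\HH^0(Y,L)$. Let $\cE$ be the subsheaf of $\bigoplus_{n=0}^4 \Fr^n_*L$ generated by the diagonal sections $(u,\ldots,u)$. The points of $B$ are fixed by $\Fr$, so the five components of any local section of $\cE$ take the same value at such a point. Since $\HH^0(Y,L(-B))=0$, every global section of $\cE$ is diagonal. Thus $\HH^0(Y,\cE)=\HH^0(Y,L)$.

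Let $y_j=Q_{j+2}$. If $|i-j| \leq 2$, then $y_j=\Fr^n(Q_i)$ for some $0 \leq n \leq 4$. Evaluating the $n$th component at $Q_i$ is then a functional on the fiber of $\cE$ at $y_j$. The choices $i=j$ and $i=\gamma(j)$ give $\ell_j$ and $\ell'_j$.
\end{proof}

\begin{notation}
Fix these data, and define $\cF$ as in Section \ref{Scartier}. Extend $\ell_j$ and $\ell'_j$ to local sections of $\cE^\vee$ which are constant in some basis of $\cE$ at $y_j$. Let $\Sigma=\{y_j \mid a_j \geq 2\}$. For $y=y_j \in \Sigma$, let $q_y=p^{a_j-1}$ and choose a local parameter $t_y \in K$.
\end{notation}

\subsection{A disconnected cover}

\begin{lemma} \label{Lcover}
Let $Y'$ be a curve of genus $O(m)$. Let $T$ be a non-empty set of $O(m)$ points of $Y'$ with local parameters $t_y$, and let $T'$ be any finite set disjoint from $T$. Let $\lambda \in k^*$ and let $q=p^b$ with $1 \leq b \leq R$. There is a cover of $Y'$ of degree $q$ and genus $O(m)$ which is \'etale over $T'$ and totally ramified over each $y \in T$, with a local parameter $\tau$ above $y$ such that
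$$t_y^{-1} \equiv \tau^{-q}+\lambda\tau \pmod{\tau^2}.$$
\end{lemma}

\begin{proof}
By Riemann-Roch, there are functions $f_0,f_1$ of degree $O(m)$ with $f_0 \equiv t_y^{-1} \bmod t_y$ and $f_1 \equiv \lambda t_y \bmod t_y^2$ for $y \in T$. Their other poles can be placed away from $T'$, and then general choices are units on $T'$. The cover $z^q+f_1z^{q-1}=f_0$ has the stated properties, with $\tau=1/z$. The bound on the genus is Castelnuovo's inequality, since $z$ has degree $O(m)$.
\end{proof}

\begin{proposition} \label{Pstart}
There exist a cover $\pi:X_0 \to Y$ of degree $O(1)$ whose components have genus $O(m)$, an element $x^\circ \in \cF \otimes \cK$, and elements $\delta_y \in \cK_y$ and $\varphi_y \in \cO_y$ for $y \in \Sigma$, with the following properties.
\begin{enumerate}
\item[(i)] The data $(X_0,x^\circ,(\delta_y))$ consist of $p$ disjoint identical copies. In particular, $\Tr \delta_y=0$.
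\item[(ii)] Each point above $y \in \Sigma$ has a local parameter $\tau$ as in Lemma \ref{Lcover}, with $q=q_y$ and some $\lambda$, and $\delta_y=\tau^{-1}$ there. Also $\Tr \varphi_y=t_y^p$ and $\Res_y(\varphi_y\,d\delta_y)=0$.
\item[(iii)] If $y \notin \Sigma$, then $x^\circ$ is a $p$th power modulo $\cF \otimes \cO_y$. If $y=y_j \in \Sigma$, then $x^\circ \equiv \ell_j^p\delta_y$ modulo $\cF \otimes \cO_y$.
\item[(iv)] For each $y \in Y$, there are $r+1$ copies in $X_0$ of one curve, and a point $P$ of that curve above $y$, as follows. If $x^{(0)},\ldots,x^{(r)}$ are the restrictions of $x^\circ$ to these copies, then the forms $d(x^{(i)}-x^{(0)})$ for $1 \leq i \leq r$ are a local basis of $\pi^*\cF \otimes \Omega^1$ at $P$. If $y \notin \Sigma$, then $\pi$ is \'etale at $P$ and each $x^{(i)}$ is regular there.
\item[(v)] For some $t \in K-K^p$ and some basis of $\cE \otimes K$, the forms $dt$, $dx_i^\circ$ and $\cC(t^l\,dx_i^\circ)$, for $1 \leq i \leq r$ and $1 \leq l \leq p-1$, are linearly independent over $K$.
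\end{enumerate}
\end{proposition}

\begin{proof}
For each value $q$ of $q_y$, apply Lemma \ref{Lcover} to $Y$ with $T=\{y \in \Sigma \mid q_y=q\}$, with $T'=\Sigma-T$, and with $\lambda=1$. Let $Y_1$ be the compositum of these covers. It has degree $O(1)$ and genus $O(m)$, and it has the local form in (ii).

Since $h^0(\cE)=m$, one has $\HH^0(Y,\cE(-A))=0$ whenever $\deg A \geq m+g_Y$. By duality, $\cE^\vee(A)$ is globally generated for some divisor $A$ of degree $O(m)$, and then so is $\cF(pA)$. Thus the pullback of $\cF$ to $Y_1$ has no $\HH^1$ after twisting by any line bundle whose degree exceeds a bound of size $O(m)$.

Choose a set $T$ of $O(m)$ points of $Y_1$, none above $\Sigma$. Consider the rational sections of $\cF$ on $Y_1$ which have polar part $\ell_j^p\tau^{-1}$ at each point above $y_j \in \Sigma$, at most simple poles on $T$, and no other poles. If $T$ is large enough, these form a non-empty affine space. Moreover, at any one point outside $T$, their regular parts take all values modulo the $p$th power of the maximal ideal. Let $X' \to Y_1$ be given by Lemma \ref{Lcover} for this set $T$ and $q=p$, chosen to be \'etale above $\Sigma$. On $X'$, all of these sections satisfy (iii).

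Take $pr+1$ copies of $X'$, each with a general such section. Let $P \in X'$ be a point which is \'etale over $Y$ and not above $T$. Choose a local parameter $t$ and a basis of $\cE$ at its image. If $x_i=\sum_n x_{i,n}t^n$ at $P$, then the forms in (v), divided by $dt$, take the values
$$1, \qquad x_{i,1}, \qquad \bigl((p-l)x_{i,p-l}\bigr)^{1/p}$$
at $P$. These are $pr+1$ linearly independent functions of the coefficients $x_{i,n}$. So (v) holds for general sections. Likewise (iv) holds at the image of $P$ and at each point of $\Sigma$. Hence (iv) holds outside a finite set $T''$ disjoint from $\Sigma$.

Repeat the construction with some $\lambda \neq 0,1$ in the first step, to obtain a curve $X''$ which is \'etale over $T''$ and whose sections have no poles above $T''$. Add $r+1$ copies of $X''$ with general sections. Now (iv) holds everywhere. Let $X_0$ consist of $p$ copies of all of these curves.

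It remains to find $\varphi_y$. At a point above $y \in \Sigma$, one has $dt_y=-t_y^2(\lambda+\cdots)\,d\tau$. Computing the residues of $\tau^{q-1}t_y^{-n}dt_y$ for $n \leq 3$ shows that $\tau^{q-1}$ has local trace $-\lambda t_y^2$ modulo $t_y^3$. Let $\varphi \in \cO_y$ equal $\tau^{q-1}$ at one point of a copy of $X'$, equal $-\tau^{q-1}$ at one point of a copy of $X''$, and vanish elsewhere. Then $\Tr \varphi$ has valuation $2$ and $\Res_y(\varphi\, d\delta_y)=0$. The element $\varphi_y=\varphi\, t_y^p/\Tr \varphi$ satisfies (ii).
\end{proof}

\subsection{Forms in the span of $dx^\circ$}

For $y \notin \Sigma$, let $\Lambda_y=\cO_y$. For $y \in \Sigma$, consider the $O_y$-module
$$\Lambda_y=\{f \in \cO_y \mid \Tr f \in t_y^{p+1}O_y, \ \Res_y(f\,d\delta_y)=0\}.$$
By (i) and (iii), $x^\circ-\ell_j^p\delta_y \in \cF \otimes \Lambda_y$ for $y=y_j \in \Sigma$. A form $\eta$ {\it annihilates} $\Lambda_y$ if $\Res_y(\Lambda_y\eta)=0$.

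\begin{lemma} \label{Lspan}
Let $\eta=u \cdot dx^\circ+\beta$, with $u \in \cE^{(p)} \otimes K$ and $\beta \in \Omega_K$.
\begin{enumerate}
\item[(a)] If $\cC\eta=v \cdot dx^\circ$ with $v \in \cE^{(p)} \otimes K$, then $v=0$, $u$ is a $p$th power, and $\beta$ is exact.
\item[(b)] If $\eta$ annihilates $\Lambda_y$, then $u$ is regular at $y$. If also $y \notin \Sigma$, then $\beta$ is regular at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $u=\sum_{l=0}^{p-1}t^lu_l^p$. Then $\cC\eta=\sum_{l \geq 1}u_l \cdot \cC(t^ldx^\circ)+\cC\beta$, and the claim follows from (v).

(b) If $y \notin \Sigma$, then $\eta$ is regular above $y$. If $y \in \Sigma$, then $\eta$ is the sum of a regular form and a $k$-linear combination of $d\delta_y$ and the forms $t_y^{-n}dt_y$. In both cases, the differences between the restrictions of $\eta$ to the copies in (iv) are regular at $P$. These differences are $u \cdot d(x^{(i)}-x^{(0)})$, so $u$ is regular. If $y \notin \Sigma$, it follows that $\beta$ is regular at the \'etale point $P$.
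\end{proof}

\begin{lemma} \label{LW0}
Let $W_0$ be the space of exact holomorphic forms on $X_0$ which lie in the $K$-span of $dt$ and the $dx_i^\circ$. Then $\dim_k W_0 \leq m$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lspan}, an element of $W_0$ has the form $u^p \cdot dx^\circ+\beta$, where $u \in \HH^0(Y,\cE)$ and $\beta$ is exact and regular outside $\Sigma$. Above $y=y_j \in \Sigma$, the form $\beta+\ell_j(u)^pd\delta_y$ is regular. A pole of $\beta$ of order $n$ pulls back to a pole of order $(n-2)q_y$. This can equal $2$ only if $p=2$ and $n=3$, which is impossible because exact forms in characteristic $2$ have even order. So $\ell_j(u)=0$ and $n \leq 2$.

Thus $u$ lies in a space of dimension $m-\#\Sigma$. Also $\beta$ lies in a space of dimension at most $\#\Sigma$, because it has no residues and $Y$ is ordinary.
\end{proof}

\section{Results on deformations} \label{Sdef}

\subsection{Handles}

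Let $Z_0 \subset Y$ be a finite set containing the $y_j$, the branch points of $\pi$, the images of the poles of $x^\circ$, and the zeros and poles of $dt$. A {\it handle} is a point $y \notin Z_0$ together with two distinct points $P_y$ and $P_y'$ above it. For a form $\eta$ which is regular above $y$, let
$$\eta[y]=(\eta/dt)(P_y)-(\eta/dt)(P'_y).$$
Let $\overline\Omega=\Omega_\cK/\Omega_K$, and write $\ast$ for the product in its symmetric algebra over $K$. The rule $(\eta \ast \eta')[y]=\eta[y]\eta'[y]$ sends each element of ${\rm Sym}^2_K\overline\Omega$ to a rational function on $X_0 \times_Y X_0$.

This map is injective. Indeed, over an algebraic closure of $K$, an element of ${\rm Sym}^2\overline\Omega$ is a quadratic form on the sum-zero hyperplane of $\overline K^n$, where $n=\deg \pi$. The function records its values on the differences $\epsilon_i-\epsilon_j$ of the standard basis vectors. A quadratic form which vanishes on the basis $\epsilon_i-\epsilon_n$ and on the differences of these vectors is zero.

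Let $\cN \subset {\rm Sym}^2_K\overline\Omega$ be the $k$-span of the following elements:
\begin{itemize}
\item $\omega \ast \omega'$, for $\omega,\omega' \in W(X_0)$;
\item $\eta \ast dx^\circ:=\sum_i \eta_i \ast dx_i^\circ$, for those $\eta \in \cE^{(p)} \otimes \Omega_\cK$ which annihilate $\cF \otimes \Lambda_y$ for all $y \in Y$.
\end{itemize}
The poles of the corresponding functions come from the zeros of $dt$, the ramification of $\pi$, and poles of bounded order above $\Sigma$. So they are bounded by the pullback of a divisor of degree $O(m)$ on $Y$. Since $\pi$ has bounded degree, $\dim_k\cN=O(m)$.

We can therefore choose a set $H$ of $O(m)$ handles, above distinct points of $Y$, such that:
\begin{enumerate}
\item[(H1)] the nodal curve obtained from $X_0$ by gluing $P_y$ to $P'_y$ for all $y \in H$ is connected;
\item[(H2)] $H$ has two disjoint subsets, on each of which evaluation is injective on $\cN$.
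\end{enumerate}
Adding a handle preserves these properties and raises the arithmetic genus by one. So there is a constant $C=C(p,R)$ such that the nodal curve can be given any arithmetic genus $g \geq Cm$. Fix such $g$ and $H$. Let $Z=Z_0 \cup H$, and let $S$ be the coordinate ring of $X_0-\pi^{-1}(Z)$.

\subsection{Smoothing the nodes}

Let $\sigma=(\sigma_y)_{y \in H}$ with $\sigma_y \in sk[[s]]$. We define subrings $\cO_y(\sigma) \subset \cK_y[[s]]$ for $y \in Z$. If $y \in Z_0$, let $\cO_y(\sigma)=\cO_y[[s]]$. If $y \in H$, let $t_y=t-t(y)$, and replace the two factors of $\cO_y[[s]]$ at $P_y$ and $P'_y$ by
$$O_y[[s]][z]/(z^2-t_yz+\sigma_y).$$
This ring is embedded by $z \mapsto (z_1,t_y-z_1)$, where $z_1=\sigma_y/t_y+\sigma_y^2/t_y^3+\cdots$ is the root divisible by $s$.

By formal patching \cite{HS}, the rings $S[[s]]$ and $\cO_y(\sigma)$ define a finite flat cover $\cX \to Y \times {\rm Spec}\, k[[s]]$. Its special fiber is the nodal curve in (H1). If every $\sigma_y$ is non-zero, then its geometric generic fiber is a smooth connected curve of genus $g$.

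The operators $d$, $\Tr$ and $\Res_y$ act on power series in $s$ coefficientwise. Two local facts are needed. First,
\begin{equation} \label{Eregular}
\Res_y(f\,df')=0 \quad \text{for } f,f' \in \cO_y(\sigma),
\end{equation}
because $f\,df'$ is a section of the relative dualizing sheaf.

Second, suppose $y \in H$ and $f=f_0+f_1z \in \cO_y(\sigma)$, with $f_0,f_1 \in O_y[[s]]$. Replace $\sigma_y$ by $\sigma_y+s^N\dot\sigma_y$, keeping $f_0$ and $f_1$ fixed. Modulo $s^{N+1}$, this changes $f$ by $s^N\dot\sigma_yf^\sharp$, where $f^\sharp$ is the reduction of $(f_1/t_y,-f_1/t_y)$ modulo $s$. The reduction of $f$ is $\bar f=(\bar f_0,\bar f_0+t_y\bar f_1)$. So, for every form $\eta$ which is regular above $y$,
\begin{equation} \label{Esharp}
\Res_y(f^\sharp\eta)=-d\bar f[y]\;\eta[y].
\end{equation}

\subsection{Deforming $x^\circ$}

For $w \in \HH^0(Y,\cE \otimes \cE^{(p)})$, let $w \cdot dx$ be the $\cE$-valued form obtained by contracting the second factor, and let
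$$\Gamma(w)=\sum_{a_j=1}(\ell'_j \otimes \ell_j^p)\bigl(w(y_j)\bigr).$$

\begin{definition}
A {\it solution} consists of $\sigma$, an element $x \in (\cF \otimes S)[[s]]$ which reduces to $x^\circ$, and elements $\xi_y \in (\cE^\vee \otimes \cK_y)[[s^{1/p}]]$ for $y \in Z$, such that the following hold with $\rho_y=x-\xi_y^p$:
\begin{enumerate}
\item[(S1)] $\rho_y \in \cF \otimes \cO_y(\sigma)$ for $y \in Z-\Sigma$;
\item[(S2)] $\rho_y \in \ell_j^p\delta_y+s(\ell'_j)^p\varphi_y+(\cF \otimes \Lambda_y)[[s]]$ for $y=y_j \in \Sigma$;
\item[(S3)] $\sum_{y \in Z}\Res_y\bigl(\xi_y \cdot (w \cdot dx)\bigr)=s^{1/p}\,\Gamma(w)$ for all $w \in \HH^0(Y,\cE \otimes \cE^{(p)})$.
\end{enumerate}
Such data form a {\it solution of order $N$} if (S1), (S2) and the $p$th power of (S3) hold modulo $s^N$.
\end{definition}

There is a solution of order $1$ with $\sigma=0$ and $x=x^\circ$. For $y \in \Sigma$, take $\xi_y=0$. For $y \in Z_0-\Sigma$, use Proposition \ref{Pstart}(iii), making the same choice on the $p$ copies. For $y \in H$, take $\xi_y$ regular with $\rho_y$ vanishing at $P_y$ and $P_y'$. Then every residue in (S3) is zero.

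\begin{proposition} \label{Plift}
Every solution of order $N \geq 1$ can be changed into a solution of order $N+1$ without altering $\sigma$, $x$ and the $\xi_y^p$ modulo $s^N$.
\end{proposition}

\begin{proof}
{\it Step 1: the linear problem.} Choose $\rho_y$ satisfying (S1) and (S2) exactly, with
$$x-\xi_y^p-\rho_y \equiv s^Nb_y \pmod{s^{N+1}}, \qquad b_y \in \cF \otimes \cK_y.$$
Let $s^{N/p}\varepsilon(w)$ be the leading term of the error in (S3). Add $s^N\dot\sigma$, $s^N\dot x$, $s^{N/p}\dot\xi_y$ and $s^N\dot\rho_y$ to the data. Here $\dot x \in \cF \otimes S$, and the coordinates of $\dot\rho_y$ lie in $\Lambda_y$ if $y \in Z_0$ and in the nodal ring $\cO_y(\sigma)/s$ if $y \in H$. The errors become
\begin{equation} \label{Elinear}
b_y+\dot x-\dot\xi_y^{\,p}-\dot\rho_y-\dot\sigma_y\rho_y^\sharp \qquad \text{and} \qquad \varepsilon(w)+\sum_{y \in Z}\Res_y\bigl(\dot\xi_y \cdot (w \cdot dx^\circ)\bigr),
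\end{equation}
where the term in $\dot\sigma_y$ is present only for $y \in H$. We must make these vanish. After raising the second expression to the $p$th power, this is a $k$-linear problem in $\dot\sigma$, $\dot x$, $\dot\xi_y^{\,p}$ and $\dot\rho_y$.

By Serre duality, the contributions of $\dot x$ and $\dot\rho_y$ span a subspace of finite codimension in $\bigoplus_{y \in Z}\cF \otimes \cK_y$. Its annihilator consists of the $\eta \in \cE^{(p)} \otimes \Omega_\cK$ which are regular away from $Z$ and annihilate every $\dot\rho_y$. So it suffices to show that
\begin{equation} \label{Eobstruction}
\sum_{y \in Z}\Res_y(b_y \cdot \eta)+\varepsilon(w)^p=0
\end{equation}
for each such $\eta$ and each $w$ for which this functional also kills the contributions of $\dot\xi_y$ and $\dot\sigma$.

{\it Step 2: the possible obstructions.} By \eqref{Eadjoint}, the functional kills the contributions of the $\dot\xi_y$ exactly when
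$$\cC\eta=-w \cdot dx^\circ.$$
Above $H$, the form $\eta$ has at most simple poles. This equation shows that its residues there vanish, so it is regular there. Hence $\eta \ast dx^\circ \in \cN$. By \eqref{Esharp}, the functional takes the value
\begin{equation} \label{Esigma}
\sum_{y \in H}\dot\sigma_y\,(\eta \ast dx^\circ)[y]
\end{equation}
on the contribution of $\dot\sigma$. If this vanishes for all $\dot\sigma$, then $\sum_i\eta_i \ast dx_i^\circ=0$ by (H2). The $dx_i^\circ$ are linearly independent in $\overline\Omega$, so this relation is a Koszul relation:
$$\eta_i=\sum_j A_{ij}\,dx_j^\circ+\beta_i,$$
where $(A_{ij})$ is an alternating matrix over $K$ and $\beta_i \in \Omega_K$. By Lemma \ref{Lspan}(a), $w=0$, the $A_{ij}$ lie in $K^p$, and the $\beta_i$ are exact. By Lemma \ref{Lspan}(b), in a basis of $\cE$ at any point $y$, the $A_{ij}$ are regular at $y$, and so are the $\beta_i$ if $y \notin \Sigma$.

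{\it Step 3: a residue identity.} For $u \in \HH^0(Y,\cE)$, the series $\Tr(u^p \cdot x)$ is, at each point of $Y$ and modulo $s^N$, the sum of a $p$th power and a regular element. This uses $\Tr \delta_y=0$. So its differential is holomorphic and exact modulo $s^N$. Since $Y$ is ordinary and $\cE$ is globally generated,
\begin{equation} \label{Etrace}
d\Tr x \equiv 0 \pmod{s^N}.
\end{equation}

For each $y \in Y$, use a basis of $\cE$ at $y$ to define
$$\Theta_y(x)=\Res_y\Bigl(\sum_{i<j}A_{ij}\,x_i\,dx_j+\sum_i x_i\beta_i\Bigr).$$
A change of basis of $\cE \otimes K$ alters the form in parentheses by $\sum_{i,j} B_{ij}x_i\,dx_j$, where $(B_{ij})$ is a symmetric matrix over $K^p$. This is exact if $p$ is odd. If $p=2$, it equals $\sum_i f_i^2x_i\,dx_i$ modulo exact forms, with $f_i \in K$. Since $\cC(f\,df)=df$ in characteristic $2$, its residue is the square of the residue of $\sum_i f_i\,d\Tr x_i$. By \eqref{Etrace}, this vanishes modulo $s^{2N}$. So in all cases one basis can be used for all $y$ modulo $s^{N+1}$. Also $\Theta_y(x)=0$ for $y \notin Z$. The residue theorem now gives
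\begin{equation} \label{Etheta}
\sum_{y \in Z}\Theta_y(x) \equiv 0 \pmod{s^{N+1}}.
\end{equation}

{\it Step 4: the obstructions vanish.} Adding a $p$th power to $x$ does not change $\Theta_y(x)$, because $A_{ij} \in K^p$ and $\beta_i$ is exact. Integration by parts then gives
$$\Theta_y(x) \equiv \Theta_y(\rho_y+s^Nb_y) \equiv \Theta_y(\rho_y)+s^N\Res_y(b_y \cdot \eta) \pmod{s^{N+1}}.$$
In view of \eqref{Etheta}, the equality \eqref{Eobstruction} follows once we show that $\Theta_y(\rho_y)=0$. For $y \notin \Sigma$, this follows from \eqref{Eregular} and Step 2.

Let $y \in \Sigma$. Each coordinate of $\rho_y$ is a constant multiple of $\delta_y$ plus a series $f$ with coefficients in $\Lambda_y+k\varphi_y$. Let $A \in O_y$ be a $p$th power. The forms $A\,\delta_y\,d\delta_y$ and $A\,f\,df'$ have no residue, and
$$\Res_y(A\,\delta_y\,df)=-\Res_y(A\,f\,d\delta_y)=0$$
by the definitions of $\Lambda_y$ and $\varphi_y$. So the quadratic part of $\Theta_y(\rho_y)$ vanishes. For the linear part, $\Res_y(\delta_y\beta_i)=0$ because $\Tr \delta_y=0$, and $\Res_y(\varphi_y\beta_i)=0$ because $t_y^p\beta_i$ is exact. Finally, $\beta_i$ annihilates $\Lambda_y$, because $\eta_i$ and the forms $A_{ij}\,dx_j^\circ$ do.
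\end{proof}

\begin{proposition} \label{Psolution}
There is a solution with $\sigma_y \equiv \dot\sigma_ys \bmod s^2$ such that every $\dot\sigma_y \in k$ is non-zero and the radical of the bilinear form
$$b_{\dot\sigma}(\omega,\omega')=\sum_{y \in H}\dot\sigma_y\,\omega[y]\,\omega'[y]$$
on $W(X_0)$ has dimension at most $m$.
\end{proposition}

\begin{proof}
By Proposition \ref{Plift}, it suffices to find such a solution of order $2$. Let $I$ be the ideal generated by the $dx_i^\circ$ in the symmetric algebra of $\overline\Omega$. View a vector in $k^H$ as a functional on $\cN$, and let $U \subset k^H$ be the annihilator of $\cN \cap I$. By \eqref{Esigma}, each element of $U$ is the $\dot\sigma$-component of a solution of the homogeneous form of \eqref{Elinear}. So the vectors $\dot\sigma$ which occur in solutions of order $2$ include a coset of $U$.

Each required condition is implied by the non-vanishing of a homogeneous polynomial in $\dot\sigma$. If such a polynomial is not identically zero on $U$, then it is not identically zero on the coset. So it suffices to satisfy each condition separately on $U$.

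By (H2), for each $y \in H$, some vector with $\dot\sigma_y \neq 0$ annihilates all of $\cN$. For the condition on $b_{\dot\sigma}$, consider the functionals $\mu$ obtained by applying a $K$-linear map $\overline\Omega \to K$ which kills the $dx_i^\circ$, and then evaluating at a general point of $Y$. Their common kernel on $W(X_0)$ is $W_0$. So some of them, say $\mu_1,\ldots,\mu_n$, form a basis of the dual of $W(X_0)/W_0$. Then $\sum \mu_i^2$ is a functional on $\cN$ which kills $\cN \cap I$. By (H2), it is given by some $\dot\sigma \in U$. The radical of this $b_{\dot\sigma}$ is $W_0$, which has dimension at most $m$ by Lemma \ref{LW0}.
\end{proof}

\section{Results on the de Rham cohomology} \label{Sderham}

Fix a solution as in Proposition \ref{Psolution}. Let $X$ be the geometric generic fiber of $\cX$. It is a smooth connected curve of genus $g$. We now verify the hypotheses of Lemma \ref{Lrecognize} for $X$.

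\subsection{The $a$-number}

The next lemma is a computation of the first-order variation of the Cartier operator; compare \cite{Koblitz}.

\begin{lemma} \label{Lanumber}
The space $W(X)$ has dimension at most $m$.
\end{lemma}

\begin{proof}
The global sections of the relative dualizing sheaf of $\cX$ form a free $k[[s]]$-module, contained in $\Omega_S[[s]]$. The relative Cartier operator acts on it coefficientwise. Its kernel is a saturated submodule of rank $\dim W(X)$. Let $\tilde\omega$ be in this kernel. Its reduction $\omega$ is exact on $X_0$, so it has no residues and lies in $W(X_0)$. It suffices to show that $\omega$ is in the radical of $b_{\dot\sigma}$.

Let $\omega' \in W(X_0)$, and write $\omega'=df$ with $f \in S$. For $y \in Z$, write $f$ as a $p$th power plus an element $f_y \in \cO_y$. For $y \in H$, we can suppose that $f_y$ vanishes at $P_y$ and $P_y'$. Then $f_y+s\dot\sigma_yf_y^\sharp$ lies in $\cO_y(\sigma)$ modulo $s^2$. The form $\tilde\omega$ annihilates $\cO_y(\sigma)$ and all $p$th powers. By the residue theorem and \eqref{Esharp},
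$$0=\sum_{y \in Z}\Res_y(f\tilde\omega)=\sum_{y \in Z}\Res_y(f_y\tilde\omega) \equiv s\,b_{\dot\sigma}(\omega,\omega') \pmod{s^2}. \qedhere$$
\end{proof}

\subsection{Classes in $\HH^1(X,\cO)$}

Extend scalars to $k[[s^{1/p}]]$. By the theorem on formal functions, $\HH^1(\cX,\cO)$ is computed by the patching data. Thus a family $(\theta_y)_{y \in Z}$ with $\theta_y \in \cK_y[[s^{1/p}]]$ defines a class $\theta$, and families coming from $S[[s^{1/p}]]$ or from the rings $\cO_y(\sigma)$ define the zero class. Frobenius acts by $p$th powers, and $\langle \theta,\omega\rangle=\sum_y\Res_y(\theta_y\omega)$. If $f \in S[[s^{1/p}]]$ and $\theta_y^p \equiv f$ modulo $\cO_y(\sigma)$ for all $y$, then $F\theta=0$ and $\Psi(\theta)=\pm df$.

\begin{proposition} \label{Pclasses}
There are classes $\theta_1,\ldots,\theta_m \in \HH^1(X,\cO)$ with $F^{a_j}\theta_j=0$ such that the forms $\omega_j=\Psi(F^{a_j-1}\theta_j)$ satisfy
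$$\langle \theta_i,\omega_j\rangle=\pm s^{1/p}\,[i=\gamma(j)].$$
\end{proposition}

\begin{proof}
Let $\theta'_j$ be the class of the family $(e_j \cdot \xi_y)$. Note that
\begin{equation} \label{Efrob}
(e_j \cdot \xi_y)^p=e_j^p \cdot x-e_j^p \cdot \rho_y.
\end{equation}
By (S1), (S2) and Proposition \ref{Pbundle}, the term $e_j^p \cdot \rho_y$ lies in $\cO_y(\sigma)$, with one exception: if $y=y_j \in \Sigma$, then it is congruent to $\delta_y$.

Suppose $a_j=1$, and let $\theta_j=\theta_j'$. By \eqref{Efrob}, $F\theta_j=0$ and $\omega_j=\pm e_j^p \cdot dx$.

Suppose $a_j \geq 2$, and write $q=q_{y_j}$ and $t_j=t_{y_j}$. Since $Y$ is ordinary, the class in $\HH^1(Y,\cO)$ of the principal part $1/t_j$ at $y_j$ is in the image of $F^{a_j}$. So there are a family $\kappa=(\kappa_y)_{y \in Z}$ on $Y$ and a function $f_j \in K$, regular outside $Z$, with
$$\kappa_y^{pq}+f_j \equiv [y=y_j]/t_j \pmod{O_y}.$$
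Let $\theta_j=\theta'_j+\pi^*\kappa$. Raise \eqref{Efrob} to the $q$th power and use that $\delta_{y_j}^q-1/t_j$ is regular. This shows that $F^{a_j}\theta_j$ is represented by the global function $(e_j^p \cdot x)^q-f_j$. So $F^{a_j}\theta_j=0$ and $\omega_j=\pm df_j$. The form $df_j$ is regular on $Y$, except that it has polar part $d(1/t_j)$ at $y_j$.

Classes pulled back from $Y$ are in the image of $F$, so they are orthogonal to $W(X)$. Thus $\langle \theta_i,\omega_j\rangle=\langle \theta'_i,\omega_j\rangle$ for all $i$ and $j$. If $a_j=1$, then (S3) and Proposition \ref{Pbundle} give
$$\langle \theta'_i,e_j^p \cdot dx\rangle=s^{1/p}\,\Gamma(e_i \otimes e_j^p)=s^{1/p}\,[i=\gamma(j)].$$

Now let $a_j \geq 2$. By \eqref{Etrace}, $\Tr(e_i^p \cdot x)=v^p$ for a power series $v$ in $s^{1/p}$ whose coefficients are regular on $Y-Z$. Let $v_y=v-\Tr(e_i \cdot \xi_y)$. Then $v_y^p=\Tr(e_i^p \cdot \rho_y)$, so $v_y$ is regular at $y$. At $y=y_j$, condition (S2) and the values of the traces of $\delta_y$, $\varphi_y$ and $\Lambda_y$ give
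$$v_y^p \equiv s\,\ell'_j(e_i)^p\,t_j^p \pmod{t_j^{p+1}}, \qquad \text{and so} \qquad v_y \equiv s^{1/p}\,[i=\gamma(j)]\,t_j \pmod{t_j^2}.$$
By the residue theorem on $Y$,
$$\langle \theta'_i,df_j\rangle=\sum_{y \in Z}{\rm res}_y\bigl((v-v_y)\,df_j\bigr)=-{\rm res}_{y_j}\bigl(v_{y_j}\,d(1/t_j)\bigr)=s^{1/p}\,[i=\gamma(j)]. \qedhere$$
\end{proof}

\section{Results on the Ekedahl-Oort type} \label{Seo}

\subsection{Prescribing the $p$-torsion}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Write the Dieudonn\'e module of $G$ as $M(\mathbf a,\gamma)$, as in Lemma \ref{Lnormal}. Then $m \leq h$, so the construction of Section \ref{Sdef} applies for every $g \geq Ch$. It gives a smooth curve $X$ of genus $g$ over an algebraic closure of $k((s))$. By Lemma \ref{Lanumber}, Proposition \ref{Pclasses} and Lemma \ref{Lrecognize}, the local-local part of $\HH^1_{\rm dR}(X)$ is $M(\mathbf a,\gamma)$. So $J_X[p] \simeq G \oplus (\ZZ/p \oplus \mu_p)^{g-h}$. The locus in ${\mathcal M}_g$ with this Ekedahl-Oort type is locally closed \cite{O:strat}. It is non-empty, so it has a point over $k$.
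\end{proof}

\subsection{The number of Ekedahl-Oort types}

Recall from \cite{O:strat} that the symmetric ${\rm BT}_1$ group schemes of rank $p^{2h}$ correspond to the sequences $[\nu_1,\ldots,\nu_h]$ with $\nu_0=0$ and $\nu_i-\nu_{i-1} \in \{0,1\}$. The Dieudonn\'e module has a flag $(N_i)$ with $VD=N_h$ and $VN_i=N_{\nu_i}$.

\begin{proof}[Proof of Theorem \ref{Tcount} for Ekedahl-Oort types]
There are $2^{\lfloor h/2 \rfloor}$ sequences with $\nu_{\lceil h/2 \rceil}=0$. For each of them, $\nu_h \leq \lceil h/2 \rceil$, and so $V^3D=VN_{\nu_h}=0$. By duality, $F^3D=0$. Theorem \ref{Tmain} applies to all of them with $h=\lfloor g/C(p,3) \rfloor$. Thus
$$2^{\lfloor h/2 \rfloor} \leq {\rm EO}_p(g) \leq 2^g. \qedhere$$
\end{proof}

\begin{remark}
These types have $a$-number at least $h/2$. So their strata have codimension at least $h^2/8$ in ${\mathcal A}_g$, which is a positive proportion of $\dim {\mathcal A}_g$.
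\end{remark}

\subsection{Newton polygons}

For coprime integers $c,d \geq 0$, let $H_{c,d}$ be the minimal $p$-divisible group of slope $c/(c+d)$. Its Dieudonn\'e module is generated by elements $\epsilon_i$ for $i \geq 0$, with $F\epsilon_i=\epsilon_{i+c}$, $V\epsilon_i=\epsilon_{i+d}$ and $p\epsilon_i=\epsilon_{i+c+d}$. Given a Newton polygon $\cP$, let $H(\cP)$ be the corresponding product of these groups. If $\cP$ is symmetric, then $H(\cP)$ is the $p$-divisible group of a principally polarized abelian variety \cite{O:foliations}. Oort proved that a $p$-divisible group over $k$ whose $p$-torsion is isomorphic to $H(\cP)[p]$ is itself isomorphic to $H(\cP)$ \cite{O:minimal}.

\begin{proof}[Proof of Theorem \ref{Tnewton}]
The generic curve is ordinary, so we can suppose that $\cP$ has $p$-rank $g-h$ with $h \geq 1$. If $c/(c+d) \geq 1/R$, then $F^R$ kills $H_{c,d}[p]$. So the local-local part $G$ of $H(\cP)[p]$ satisfies the hypotheses of Theorem \ref{Tmain}, and $g \geq Ch$. Thus there is a smooth curve $X$ of genus $g$ with $J_X[p] \simeq H(\cP)[p]$. By Oort's theorem, $J_X[p^\infty] \simeq H(\cP)$.
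\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcount} for Newton polygons]
Let $n=\lfloor (g/C(p,3))^{1/3} \rfloor$. For large $n$, the number of reduced fractions in $(1/3,1/2)$ with denominator at most $n$ is at least a positive constant times $n^2$. The sum of their denominators is at most $n^3$. For each subset of these fractions $\lambda$, take one simple factor of slope $\lambda$ and one of slope $1-\lambda$, and add slopes $0$ and $1$ to reach height $2g$. By Theorem \ref{Tnewton}, all of these polygons occur. This gives the lower bound.

For the upper bound, there are at most $i+1$ slopes with denominator $i$. So, for $0<z<1$, the number of Newton polygons of height $2g$ is at most $z^{-2g}\prod_{i \geq 1}(1-z^i)^{-i-1}$. For $z=\exp(-g^{-1/3})$, this is $\exp(O(g^{2/3}))$.
\end{proof}

\end{document}
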